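\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Sp}{\mathbb S}\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}\newcommand{\cZ}{\mathcal Z}\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{The maximum of the potential of the one-component Coulomb gas on a sphere, and freezing of an external charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At $\beta=2$, the potential generated by $N$ particles of the one-component Coulomb gas on a sphere is the normalised logarithm of the characteristic polynomial of the spherical ensemble. We prove that its maximum, less $\sqrt2\log N-\frac3{2\sqrt2}\log\log N$, converges in law to a Gumbel variable shifted by the logarithm of the critical Gaussian multiplicative chaos. This is the two-dimensional form of the Fyodorov--Hiary--Keating conjecture. We also find the limiting Gibbs measure of a mobile external charge throughout its frozen phase. With any number of macroscopic external charges, the same centring is correct to order one inside the droplet, in every phase.
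\end{abstract}

\section{Introduction}
\subsection{The model system and the freezing effect}

Let $\Sp$ be the sphere of radius $1/2$, $\sigma$ its area measure normalised to mass one, and $d(x,y)\le1$ the chord length. The one-component Coulomb gas at $\beta=2$ is the law $\PP$ of $N$ points with density proportional to
\begin{equation}\label{gas}
\prod_{1\le j<k\le N}d(x_j,x_k)^2 .
\end{equation}
Stereographic projection turns the points into the eigenvalues of $G_1^{-1}G_2$, with $G_1,G_2$ independent complex Ginibre matrices \cite{Kr09}. Put
\[
\cL(g)=\sum_{j=1}^Ng(x_j)-N\int g\,d\sigma,\qquad
X(y)=\cL\big(\log d(y,\cdot)^2\big).
\]
Thus $X$ is $\log\big(|\det(zG_1-G_2)|^2/(1+|z|^2)^N\big)$ minus its average over the sphere.

Inserting an external charge of strength $\lambda$ at $y$ multiplies \eqref{gas} by $e^{\lambda X(y)}$, up to a constant. The partition function of Byun, Forrester and Lahiry \cite{BFL25} is therefore, up to explicit factors, $\E\, e^{\lambda_0X(y_0)+\lambda_1X(y_1)}$ with $\lambda_0,\lambda_1$ proportional to $N$. Such moments describe $X$ at prescribed points. Our concern is the whole landscape $y\mapsto X(y)$ in a typical configuration: how high it reaches, and where an external charge goes when it is free to move in it.

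The field $X$ converges, as a distribution, to the centred Gaussian field $\Phi$ with covariance $-\log d(x,y)^2-1$. Define $v_t\in(0,1]$ by $\log(1/v_t)-1+v_t=t$, and let $\Phi_t(y)$ be the limit of $\cL(\log\max\{d(y,\cdot)^2,v_t\})$. This is an average of $\Phi$ around $y$, and $t\mapsto\Phi_t(y)$ is a standard Brownian motion. The critical chaos $\cZ$ is the limit in probability, as $K\to\infty$ through the integers, of
\begin{equation}\label{DK}
D_K(dy)=\big(\sqrt2K-\Phi_K(y)\big)_+\,e^{\sqrt2\Phi_K(y)-K}\,\sigma(dy);
\end{equation}
see Appendix B. Set
\[
m_N=\sqrt2\log N-\frac3{2\sqrt2}\log\log N .
\]

\begin{thm}\label{T1}
There is a constant $C_*\in(0,\infty)$ such that, for every real $r$,
\[
\lim_{N\to\infty}\PP\Big(\max_{\Sp}X\le m_N+r\Big)=\E\exp\big(-C_*e^{-\sqrt2r}\cZ(\Sp)\big).
\]
\end{thm}

We deduce this from the limit of the Boltzmann weight of a mobile external charge.

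\begin{thm}\label{T2}
Let $\lambda>\sqrt2$ and $W(dy)=Ne^{\lambda(X(y)-m_N)}\sigma(dy)$. Then $(W,X)$ converges in law to a pair $(W_\infty,\Phi)$. There is a constant $C_\lambda\in(0,\infty)$ such that, for continuous $\phi\ge0$,
\begin{equation}\label{stable}
\E\big[e^{-W_\infty(\phi)}\,\big|\,\Phi\big]=\exp\Big(-C_\lambda\int\phi^{\sqrt2/\lambda}\,d\cZ\Big).
\end{equation}
\end{thm}

Given $\Phi$, the limit is a stable random measure, and so is purely atomic. The charge thus freezes onto a few peaks, whose normalised weights have the Poisson--Dirichlet law of parameter $\sqrt2/\lambda$.

Now add external charges of integer strengths $Q_iN$, with $Q_i>0$ fixed, at points $a_0,\dots,a_k$. This multiplies \eqref{gas} by $\prod_{i,j}d(x_j,a_i)^{2Q_iN}$. The support of the resulting equilibrium measure is called the droplet.

\begin{cor}\label{C1}
For this gas, and any closed spherical cap $\Omega$ in the interior of the droplet, the sequence $\max_\Omega(X-\E X)-m_N$ is tight.
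\end{cor}

\subsection{Earlier work}

Fyodorov, Hiary and Keating \cite{FHK12} conjectured the analogues of Theorems \ref{T1} and \ref{T2} for the characteristic polynomial of a Haar unitary matrix. They built on the theory of freezing in logarithmically correlated potentials \cite{CLD01}. For that model the leading term of the maximum was proved in \cite{ABB17}, the second term in \cite{PZ18}, tightness in \cite{CMN18}, and convergence in law in \cite{PZ25}.

In two dimensions the leading term is due to Lambert \cite{La20} for the Ginibre ensemble. It was extended to general $\beta$ and general potentials in \cite{LLZ24,Pe24}, and to matrices with independent entries in \cite{CL25}. Moments with charges of order one were computed in \cite{WW19,BDHK25}, and \cite{BDHK25} deduces convergence to multiplicative chaos in the subcritical range, here $\lambda<\sqrt2$. Partition functions with point charges are expanded in \cite{BFL25,BKSY25,BYY26}. To our knowledge, the term $\log\log N$, tightness, the limit law and the frozen measure were all open for Coulomb gases with a two-dimensional droplet.

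For branching random walks and Gaussian fields, results of this kind are in \cite{Ai13,BDZ16,MRV16,BL18}. From these works we take the use of barriers, the change of measure along one path, and the decomposition into concentric annuli. The independence of the distances from a centre of symmetry is due to Kostlan \cite{Ko92}; see also \cite{HKPV06}.

The constants $C_*$ and $C_\lambda$ are not obtained in closed form, and the method is confined to $\beta=2$. With macroscopic charges we prove tightness only.

\subsection{Method and outline}

Every point of the sphere is a centre of symmetry, and remains one when a charge is inserted there. In \S\ref{S2} we use this to show that the increment of the averaged potential across an annulus is nearly Gaussian and nearly independent of all particles outside that annulus. In \S\ref{S3} this transfers barrier estimates from Gaussian walks to the gas, and gives the upper bound on $X$. In \S\ref{S4} we insert a charge of critical strength and derive an identity for $\E[W(\phi)e^{-W(\phi)}\mid\Phi]$. The identity is a differential equation whose solution is \eqref{stable}. Corollary \ref{C1} is proved in \S\ref{S5}. The appendices contain the Gaussian estimates.

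\section{The gas seen from one point}\label{S2}
\subsection{Scales and tilted laws}

Fix $\lambda>\sqrt2$ and take $N$ large. Positive constants $C,c$ depend only on $\lambda$ unless indicated otherwise. Put
\[
n=\lfloor\log N\rfloor,\qquad h=\frac{\log N}n\to1,\qquad\gamma=\frac{m_N}{\log N}\uparrow\sqrt2 .
\]
Times are integers. Let $u_t=v_{ht}$ for $0\le t<n$, $u_t=1$ for $t<0$, and $u_t=0$ for $t\ge n$. Then $u_{t-1}\ge eu_t$ for $t\ge1$, and $k_t:=Nu_t\asymp e^{n-t}$ for $0\le t<n$. Define
\[
B_t(x)=\{d(x,\cdot)^2\le u_t\},\qquad
X_t(x)=\cL\big(\log\max\{d(x,\cdot)^2,u_t\}\big),\qquad S_t(x)=\gamma ht-X_t(x).
\]
When the centre $x$ is fixed we omit it, and write $\cA_t=B_{t-1}\setminus B_t$.

We have $S_0=0$ and $S_n=m_N-X$. The variable $S_t$ is a function of the particles off $B_t$, and later increments are functions of the particles in $B_t$. Since $X-X_{n-1}\le k_{n-1}$,
\begin{equation}\label{last}
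S_n\ge S_{n-1}-C.
\end{equation}

For $0\le a<b\le n$ let $\Q_{a,b}$ be the law whose density with respect to $\PP$ is proportional to $e^{\gamma(X_b(x)-X_a(x))}$. We write $\Q_{a,b}[\,\cdot\,]$ for its expectation. Call $u=d(x,\cdot)^2$ the radius of a particle. The tilt gives each particle the weight $w(u)=\min\{\max\{u,u_b\},u_a\}^\gamma$. With $\vartheta$ the angle about $x$, the law $\Q_{a,b}$ is the squared Slater determinant $|\det\varphi_j(x_k)|^2/N!$ of the orthonormal orbitals
\[
\varphi_j\propto e^{i(j-1)\vartheta}\big(u^{j-1}(1-u)^{N-j}w(u)\big)^{1/2},\qquad 1\le j\le N.
\]
The case $w=1$ is $\PP$. Let $U_j$ be independent radii with densities $|\varphi_j|^2$.

\begin{prop}\label{mix}
Let $T\subset\Sp$ be invariant under rotations about $x$. The particles in $T$, together with the radii of the other particles, can be sampled as follows. Draw the $U_j$, and let $I$ be the set of indices for which they fall in $T$. Place $|I|$ particles according to the Slater determinant of the normalised restrictions $\varphi_j|_T$, $j\in I$. The other radii are $U_j$, $j\notin I$. The same holds for any subfamily of the orbitals.
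\end{prop}

\begin{proof}
Let $F$ be bounded, and radial off $T$. Andr\'eief's identity, followed by expansion along the diagonal matrix coming from $T^c$, gives
\[
\E\prod_kF(x_k)=\det\Big(\int F\varphi_i\bar\varphi_j\Big)
=\sum_I\prod_{j\notin I}\int_{T^c}F|\varphi_j|^2\cdot\det\Big(\int_TF\varphi_i\bar\varphi_j\Big)_{i,j\in I}.\qedhere
\]
\end{proof}

Under $\PP$, $U_j$ has the law $\mathrm{Beta}(j,N+1-j)$. Hence $\xi_j=\log(NU_j/j)$ satisfies $\E e^{\theta\xi_j}\le e^{C(|\theta|+\theta^2)/j}$ for $\theta\ge-j/2$. The tilt multiplies the law of $U_j$ by $\varrho_j=w(U_j)/\E w(U_j)$, and $\log w$ is $\gamma$-Lipschitz in $\log u$. Therefore
\begin{equation}\label{conc}
\|\varrho_j-1\|_{L^4(\PP)}\le Cj^{-1/2},\qquad \mathrm{Prob}(|\xi_j|>v)\le Ce^{-c\sqrt j\,v},
\end{equation}
the second bound holding under $\PP$ and under every tilt. We shall use it together with
\begin{equation}\label{sum}
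\sum_{j:\,|j-k|>k^{2/3}}e^{-c\sqrt j\,|\log(j/k)|}\le Ck^{-c'}.
\end{equation}
By \eqref{conc}, $S_t-S_{t-1}$ has bounded moments of every order under all these laws. Indeed it is a sum of independent terms, of which $O(k_{t-1})$ fluctuate on the scale $k_{t-1}^{-1/2}$ and have mean $O(1/k_{t-1})$, while the rest are summable.

With $f=\gamma^{-1}\log w$, independence gives
\[
\log\E e^{\gamma(X_b-X_a)}=\sum_j\big(\tfrac12\gamma^2\Var f(U_j)+O(j^{-3/2})\big).
\]
The variance is at most $1/j+C/j^2$, and is $O(e^{-c\sqrt j})$ unless $k_b/2\le j\le2k_a$. So the sum is at most $\frac12\gamma^2h\ell+C$, where $\ell=b-a$. Also $h\ell(1-\gamma^2/2)\le\frac32\frac\ell n\log(n+1)\le\frac32\log(\ell+1)$. It follows that, for $F\ge0$,
\begin{equation}\label{tilt}
\E F\le Ce^{-\ell}\ell^{3/2}\,\Q_{a,b}\big[e^{\gamma(S_b-S_a)}F\big].
\end{equation}
For $(a,b)=(0,n)$ the expectation is a product of gamma functions. Stirling's formula gives $\E e^{\gamma X}\sim C_0N^{\gamma^2/2}$ with $C_0>0$, and hence
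\begin{equation}\label{C0}
Ne^{-\gamma m_N}\E e^{\gamma X}\sim C_0n^{3/2}.
\end{equation}

\subsection{Three consequences of independent radii}

\begin{prop}\label{step}
Let $a<t\le b$ and $t<n$. Under $\Q_{a,b}$, consider the pair formed by $S_t-S_{t-1}$ and the particles off $\cA_t$. Replacing $S_t-S_{t-1}$ by an independent $N(0,h)$ variable changes its law by at most $Ce^{-c(n-t)}$ in total variation.
\end{prop}

\begin{proof}
Write $k=k_t$, $J=\{j:k_t+k^{2/3}<j<k_{t-1}-k^{2/3}\}$, and $f(u)=\log\min\{\max\{u,u_t\},u_{t-1}\}$. Apply Proposition \ref{mix} with $T=\cA_t^c$. By \eqref{conc} and \eqref{sum}, outside an event of probability $Ck^{-c}$ all $U_j$ with $j\in J$ fall in $\cA_t$. Up to this error we may take them to be independent $\mathrm{Beta}(j+\gamma,N+1-j)$ variables, superposed on the independent system formed by the other orbitals. That system supplies all particles off $\cA_t$. Then
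\[
X_t-X_{t-1}=Z+R,\qquad Z=\sum_{j\in J}(\log U_j-\E_\PP\log U_j),
\]
where $R$ is a function of the other system.

Up to a constant of size $Ck^{-c}$, $R$ has the law of $\sum_{j\notin J}(f(U_j)-\E_\PP f(U_j))$. The $O(k^{2/3})$ indices within $k^{2/3}$ of $k_t$ or $k_{t-1}$ contribute $O(1/k)$ each to its mean and variance. The others are covered by \eqref{sum}. Thus the mean of $|R|$ is at most $Ck^{-c}$.

The sum $\sum_{j\in J}(1/j-1/N)$ equals $h+O(k^{-1/3})$, by the definition of $u_t$. So $Z$ has mean $\gamma h$ and variance $h$, with errors $O(k^{-1/3})$. By the Berry--Esseen theorem its distribution function is within $Ck^{-1/3}$ of that of $N(\gamma h,h)$. Its density is log-concave, and hence of bounded variation. Comparison of histograms therefore gives distance $Ck^{-c}$ in total variation. For the same reason, translation by $R$ costs at most $C|R|$.
\end{proof}

Let $\mathcal F_s$ be generated by the particles in $B_{s-3}\setminus B_{s+3}$ and the number of particles in $B_{s+3}$.

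\begin{prop}\label{loc}
{\rm(a)} On $\mathcal F_s$, the density of $\Q_{a,b}$ with respect to $\PP$ has $L^2(\PP)$ norm at most $C$.

{\rm(b)} Fix $K$ and let $N\to\infty$. Under $\Q_{0,n}$, the following hold in total variation. The particles off $B_K$ have asymptotically the same law as under $\Q_{0,K}$. They are asymptotically independent of the particles in $B_{n-K}$. The latter, rescaled by $\sqrt N$, converge in law.
\end{prop}

\begin{proof}
(a) Use Proposition \ref{mix} with $T=B_{s-3}\setminus B_{s+3}$. Record the particles in $T$ and, for $j\notin I$, the side of $T$ on which $U_j$ lies. The radii in $T$ are distributed as $(U_j)_{j\in I}$. So the likelihood ratio of the record has second moment $\prod_j(1+\chi_j)$. Here $\chi_j$ is the variance of the conditional expectation of $\varrho_j$, given $U_j$ if it falls in $T$ and given its side otherwise. By \eqref{conc}, $\chi_j\le C/j$ always, and $\chi_j\le Ce^{-c\sqrt j}$ unless $k_{s+3}/2\le j\le2k_{s-3}$. Hence $\sum\chi_j\le C$.

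(b) For $T=B_K^c$, the two tilts have the same normalised restricted orbitals. The same computation, now using \eqref{sum}, shows that the law of $I$ under either tilt is within $o(1)$ of its law under $\PP$. This proves the first claim.

Next restrict the orbitals with $j\le\sqrt N$ to $B_K$, and the others to $B_{n-K}^c$. They stay orthogonal, and the overlap of the old and new normalised Slater determinants tends to one. The new kernel vanishes between $B_{n-K}$ and $B_K^c$, which gives independence.

Finally $k_{n-j}\to e^{j-1}$, and the rescaled orbitals converge to multiples of $z^{j-1}|z|^{\sqrt2}e^{-|z|^2/2}$. The probabilities that $U_j\le u_{n-K}$ converge and are uniformly summable. Proposition \ref{mix} gives the last claim.
\end{proof}

\begin{prop}\label{lin}
For $p\ge1$, $\|\cL(g)\|_{L^p(\PP)}\le C_p(\|g\|_\infty+\|\nabla g\|_{L^2})$.
\end{prop}

\begin{proof}
This is a concentration bound of the type in \cite{BD14}. We have
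\[
\Var\cL(g)=\tfrac12\iint(g(x)-g(y))^2N^2(1-d(x,y)^2)^{N-1}\,d\sigma\, d\sigma\le C\|\nabla g\|_{L^2}^2 .
\]
Let $V$ be the span of the orbitals. The second derivative of $\log\E e^{\theta\cL(g)}$ is the squared Hilbert--Schmidt norm of multiplication by $g$, as a map from $V$ to $L^2/V$, with the norms of $L^2(e^{\theta g}\sigma)$. For $|\theta|\|g\|_\infty\le1$ it is thus at most $e^2\Var\cL(g)$. This bounds an exponential moment.
\end{proof}

For $g\in H^1$, $\cL(g)$ converges in law to a centred Gaussian variable of variance $\frac1{4\pi}\int|\nabla g|^2$, the integral being with respect to area \cite{RV07}. Proposition \ref{lin} and Kolmogorov's continuity criterion then show that $X_t\to\Phi_t$ in law in $C(\Sp)$, jointly over fixed times $t$. They also give $\E e^{\gamma X_K}\to e^K$, using the exponential moment bounds above.

\section{Conditioning on a barrier}\label{S3}
\subsection{Decoupling}

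Fix a centre $x$, times $a<b$, and numbers $A\ge1$ and $|y_0|\le A$. Put $\Q=\Q_{a,b}$, $\ell=b-a$, $\kappa=\min\{1,\lambda-\sqrt2\}$, and
\[
Y_t=S_t-S_a,\qquad\rho(t)=\max\{0,\min\{t-a,b-t\}\}.
\]
The barrier is the curve $-A-\rho(t)^{1/20}$. The associated weight is
\begin{equation}\label{Psi}
\Psi=\ell^{3/2}e^{-\kappa|Y_b-y_0|}\,\one\{Y_t\ge-A-\rho(t)^{1/20}\text{ for }a<t<b\}.
\end{equation}
Let $p_{s,r}(y,y')$ be the transition density from time $s$ to time $r$ of the walk with $N(0,h)$ steps, killed if it is below the barrier at an intermediate time. The next proposition is proved in Appendix A.

\begin{prop}\label{walk}
{\rm(a)} With $\Lambda=A+\rho(s)^{1/20}+\rho(r)^{1/20}$,
\[
p_{s,r}(y,y')\le C(r-s)^{-3/2}(\Lambda+|y|)(\Lambda+|y'|).
\]
{\rm(b)} Let $(a,b)=(0,n)$, fix $A,s,K$, and let $N\to\infty$. Locally uniformly in $y,y'$,
\begin{align*}
\liminf n^{3/2}p_{s,n-K}(y,y')&\ge\sqrt{2/\pi}\,(y+A)_+(y'+A)_+,\\
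\limsup n^{3/2}p_{K,n-K}(y,y')&\le(1+\epsilon_K)\sqrt{2/\pi}\,yy'\qquad(y,y'\ge K^{1/10}),
\end{align*}
where $\epsilon_K\to0$ as $K\to\infty$ with $A$ fixed.
\end{prop}

\begin{prop}\label{dec}
Let $a\le s\le r\le\min\{b,n-1\}$, and let $F\ge0$ be a function of the particles off $B_s\setminus B_r$. Let $\Theta$ be a function of those particles and of the increments $Y_t-Y_{t-1}$, $s<t\le r$, with $|\Theta|\le F\Psi$. Obtain $\bar\Theta$ by integrating these increments against independent $N(0,h)$ laws. Then
\begin{align}
|\Q[\Theta]-\Q[\bar\Theta]|&\le C(A+s-a)^2e^{-c(n-r)}\|F\|_{L^2(\Q)},\label{d1}\\
\Q[|\Theta|]&\le C\big(A+(s-a)+(b-r)\big)^2\|F\|_{L^2(\Q)}.\label{d2}
\end{align}
\end{prop}

\begin{proof}
Let $\Theta_t$ and $\Psi_t$ be the results of integrating out the increments at times $s+1,\dots,t$. Then
\[
\Psi_t\le C\big(A+(s-a)+(b-t)+|Y_s|+|Y_b-Y_t|\big)^2 .
\]
This follows from Proposition \ref{walk}(a) if $t-s\ge\ell/2$, and from $\Psi_t\le\ell^{3/2}$ otherwise. Increments have bounded moments, so $\|\Psi_t\|_{L^4(\Q)}\le C(A+(s-a)+(b-t))^2$.

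Now $\Theta_{t-1}$ is a function of the $t$-th increment and the particles off $\cA_t$. Replacing that increment by a Gaussian one and averaging gives $\Theta_t$. By Proposition \ref{step} and H\"older's inequality,
\[
|\Q[\Theta_{t-1}]-\Q[\Theta_t]|\le Ce^{-c(n-t)}\big(A+(s-a)+(b-t)\big)^2\|F\|_{L^2(\Q)}.
\]
Summation over $t\le r$ gives \eqref{d1}. Applying \eqref{d1} to $|\Theta|$, with the bound on $\Psi_r$, gives \eqref{d2}.
\end{proof}

In particular $\Q[\Psi]\le CA^2$. If $F\ge0$ is $\mathcal F_s$-measurable, then
\begin{equation}\label{thin}
\Q[F\Psi]\le C(A+\rho(s))^2\|F\|_{L^4(\PP)}.
\end{equation}
To see this, apply \eqref{d2} to the longer of the two parts of $[a,\min\{b,n-1\}]$ outside $(s-3,s+3)$, and use Proposition \ref{loc}(a). If both parts are empty, $\ell$ is bounded and the claim is immediate.

\subsection{Linear statistics under the conditioning}

For a Lipschitz function $g$ and $1\le s\le n$, let $\|g\|_s$ be the oscillation of $g$ on $B_{s-2}\setminus B_s$ plus the $L^2$ norm of $\nabla g$ there. For $1\le s<n$ let $\psi_s$ equal $1$ on $B_s$, vanish off $B_{s-1}$, and be linear in $u$ in between.

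Choose a value $\bar g_s$ of $g$ on $\cA_s$. Put $g^{(s)}=(1-\psi_s)g+\psi_s\bar g_s$, with $g^{(0)}=\bar g_1$ and $g^{(n)}=g$. The difference $g^{(s)}-g^{(s-1)}$ vanishes off $B_{s-2}$ and is constant on $B_s$. Its norms in Proposition \ref{lin} are at most $C\|g\|_s$. So \eqref{thin} gives
\begin{equation}\label{linQ}
\Q\big[\Psi|\cL(g)|^p\big]^{1/p}\le C_p\sum_s(A+\rho(s))^{2/p}\|g\|_s .
\end{equation}
By Proposition \ref{loc}(a), the same holds with $\Psi$ and the factors $(A+\rho(s))^{2/p}$ omitted.

\begin{prop}\label{hol}
Let $0\le t'\le t<n$. Let $H$ be the $\frac15$-H\"older seminorm of $X_t-X_{t'}$ on $B_{t-4}(x)$, with lengths in units of $\sqrt{u_t}$. Then $\Q[\Psi(1+H)^p]\le C_p(A+\rho(t))^2$ for every $p\ge1$.
\end{prop}

\begin{proof}
Take $y,y'\in B_{t-4}$ at distance $\delta\sqrt{u_t}$, and let
\[
g=\log\max\{d(y,\cdot)^2,u_t\}-\log\max\{d(y',\cdot)^2,u_t\}.
\]
Then $\|g\|_\infty\le C\delta$. Also $\|\nabla g\|_{L^2}\le C\delta^{1/2}$, the main contribution coming from the symmetric difference of the two caps. Since $|\nabla g|\le C\sqrt{u_t}/\max\{u,u_t\}$, we have in addition $\|g\|_s\le Ce^{-|s-t|/2}$. Hence $\|g\|_s\le C\delta^{1/4}e^{-|s-t|/4}$.

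The corresponding function at time $t'$ obeys this bound with $t'$ and $C\delta e^{-(t-t')/2}$ in place of $t$ and $\delta$. So both functions have norms at most $C\delta^{1/4}e^{-|s-t|/8}$. Apply \eqref{linQ} with large $p$, and Kolmogorov's criterion for the finite measure $\Psi\,d\Q$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{up}
Let $0\le a<n$, $\Omega=B_{a-4}(x_0)$, $Y_t(y)=S_t(y)-S_a(y)$ and $f(t)=A+\min\{t-a,n-t\}^{1/20}$. With $\PP$-probability at least $1-Ce^{-A}$,
\[
Y_t(y)\ge-f(t)\quad(y\in\Omega,\ a<t<n),\qquad N\int_\Omega e^{-\lambda Y_n}d\sigma\le e^{(\lambda+2)A}.
\]
\end{prop}

\begin{proof}
Let $\tau$ be the first time at which the first inequality fails at some point of $\Omega$. Suppose $\tau=t$, with failure at $y$. Let $H^*$ be the $\frac15$-H\"older seminorm of $Y_t$ on $B_t(y)$, in units of $\sqrt{u_t}$. Then $Y_t<1-f(t)$ on a subset of $\Omega\cap B_t(y)$ of area at least $cu_t(1+H^*)^{-10}$. At each point $x$ of that subset, the seminorm $H(x)$ of Proposition \ref{hol}, with $t'=a$, is at least $H^*$. Therefore
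\[
\one_{\tau=t}\le Ce^t\int_\Omega\one\{Y_r(x)\ge-f(r)\text{ for }r<t,\ Y_t(x)<1-f(t)\}\,(1+H(x))^{10}\sigma(dx).
\]
Take expectations and use \eqref{tilt} with $b=t$. Since $f(r)\le f(t)+\min\{r-a,t-r\}^{1/20}$, the resulting weight is at most $Ce^{-\gamma f(t)}\Psi$. Here $\Psi$ is \eqref{Psi} on $[a,t]$, with $f(t)$ in place of $A$ and $y_0=1-f(t)$. As $\sigma(\Omega)\le Ce^{-a}$, Proposition \ref{hol} gives
\[
\PP(\tau=t)\le Cf(t)^2e^{-\gamma f(t)}.
\]
The sum over $t$ is at most $Ce^{-A}$.

Next restrict the integral in the statement to the points satisfying the first inequality. There $Y_n\ge-A-C$ by \eqref{last}, so $e^{-(\lambda-\gamma)Y_n}\le Ce^{\lambda A}e^{-\kappa|Y_n+A|}$. By \eqref{tilt} and \eqref{d2}, the restricted integral has expectation at most $CA^2e^{\lambda A}$. Markov's inequality completes the proof.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}
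\subsection{Insertion of a critical charge}

From now on $(a,b)=(0,n)$, $\Q=\Q_{0,n}$ and $\rho(t)=\min\{t,n-t\}$. Fix an integer $A\ge1$, on which constants may now depend. Let $\mathcal B(x)$ be the event that $S_t(x)\ge-A-\rho(t)^{1/20}$ for $0<t<n$. Let $W^A$ be the restriction of $W$ to the points where $\mathcal B$ holds.

By Proposition \ref{up}, $W(\Sp)$ is tight, and $\PP(W^A\ne W)\le C_1e^{-A}$ with $C_1$ independent of $A$. By \eqref{C0}, for $F\ge0$,
\begin{equation}\label{palm}
\E[W^A(\phi)F]=(C_0+o(1))\int\phi(x)\,\nu_x[F]\,\sigma(dx),\qquad
d\nu_x=n^{3/2}e^{-(\lambda-\gamma)S_n(x)}\one_{\mathcal B(x)}\,d\Q .
\end{equation}
By \eqref{last}, $d\nu_x\le C\Psi\,d\Q$ with $y_0=0$. So $\nu_x$ has bounded mass and obeys the estimates of \S\ref{S3}.

\begin{prop}\label{rep}
For $0<t<n$ we have $\nu_x(S_t<\rho(t)^{1/10})\le C\rho(t)^{-11/10}$. Moreover, for every $\epsilon>0$,
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\nu_x\big(W(B_L\setminus B_{n-L})>\epsilon\big)=0 .
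\]
\end{prop}

\begin{proof}
We may assume that $\rho=\rho(t)$ is large. Apply \eqref{d1} with $s=0$ and $r=n-\lceil\rho^{1/20}\rceil$. The error is at most $Ce^{-c\rho^{1/20}}$. The main term is at most
\[
Cn^{3/2}\,\Q\Big[\int_{-A-\rho^{1/20}}^{\rho^{1/10}}dy\int dy'\,p_{0,t}(0,y)\,p_{t,r}(y,y')\,e^{-\kappa|y'+S_n-S_r|}\Big].
\]
By Proposition \ref{walk}(a) this is $O(\rho^{-3/2}\rho^{2/20}\rho^{3/10})$, which proves the first claim.

For the second, let $H$ be the seminorm of Proposition \ref{hol} with $t'=0$. Then
\[
W(\cA_{t-3})\le e^{-\lambda S_t(x)+CH}V_t,\qquad V_t=N\int_{\cA_{t-3}}e^{-\lambda(S_n(y)-S_t(y))}\sigma(dy).
\]
The variable $V_t$ depends only on the particles in the caps $B_t(y)$, $y\in\cA_{t-3}$. So it is $\mathcal F_{t-3}$-measurable. Proposition \ref{up} with $a=t$, and \eqref{thin}, give
\[
\nu_x\big(V_t>e^{\rho^{1/20}}\big)\le C\rho^2e^{-c\rho^{1/20}}.
\]
Proposition \ref{hol} gives $\nu_x(H>\rho^{1/20})\le C\rho^{-2}$. Hence, off a set of $\nu_x$-measure $C\rho^{-11/10}$, we have $W(\cA_{t-3})\le\exp(-\lambda\rho^{1/10}+C\rho^{1/20})$. Both bounds are summable in $t$.
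\end{proof}

\subsection{Separation of the largest and smallest scales}

Fix a continuous $\phi>0$. Let $G$ be a Lipschitz function, with values in $[0,1]$, of finitely many statistics $\cL(f_i)$ with $f_i$ smooth. Let $K$ be large and $L=\lfloor K/4\rfloor$. We write $o_K(1)$ for a quantity that tends to zero, uniformly in $x$, when $N\to\infty$ and then $K\to\infty$.

Define
\begin{align*}
\hat X(y)&=\cL\big(\psi_{n-K+1}\log[d(y,\cdot)^2/d(x,\cdot)^2]\big),&&y\in B_{n-L},\\
\check X(y)&=X(y)-\cL\big(\psi_K\log[d(y,\cdot)^2/d(y,x)^2]\big),&&y\notin B_L.
\end{align*}
The first is a function of the particles in $B_{n-K}$, and the second of those off $B_K$. Put
\[
\hat W=N\int_{B_{n-L}}e^{\lambda\hat X}d\sigma,\qquad\check W=N\int_{B_L^c}\phi\,e^{\lambda(\check X-m_N)}d\sigma .
\]
Obtain $\check G$ from $G$ by replacing each $f_i$ by $f_i-\psi_K(f_i-f_i(x))$.

The difference $X(y)-X(x)-\hat X(y)$ is a linear statistic. Its norms $\|\cdot\|_s$ vanish for $s>n-K+2$ and are otherwise at most $Ce^{-(n-L-s)/2}$. The norms for $X(y)-\check X(y)$ vanish for $s<K$ and are otherwise at most $Ce^{L-s/2}$. The same bounds hold for the Lipschitz constants in $y$, measured in the first case in units of $\sqrt{u_{n-L}}$.

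By \eqref{linQ} and Kolmogorov's criterion, the suprema over $y$ of both differences are $O(e^{-cK})$ in $L^2(\nu_x)$. So is $G-\check G$. The last two estimates also hold in $L^2(\Q_{0,K})$. With Proposition \ref{rep} we obtain
\begin{equation}\label{split}
\nu_x\big[e^{-W(\phi)}G\big]=\nu_x\big[\exp(-\phi(x)e^{-\lambda S_n}\hat W)\,e^{-\check W}\check G\big]+o_K(1).
\end{equation}

For $s\ge0$ and real $y$, put $\zeta=y+S_n-S_{n-K}$ and
\[
\Xi_s(y)=e^{-(\lambda-\gamma)\zeta}\exp(-se^{-\lambda\zeta}\hat W)\,\one\{y+S_t-S_{n-K}\ge-A-(n-t)^{1/20}\text{ for }n-K\le t<n\}.
\]
This is a function of the particles in $B_{n-K}$, and it is at most $Ce^{-\kappa|\zeta|}$. By Proposition \ref{loc}(b), the limit
\[
c_{A,K}(s)=\sqrt{2/\pi}\,\lim_{N\to\infty}\Q\Big[\int_0^\infty y\,\Xi_s(y)\,dy\Big]
\]
exists. Define $c'_{A,K}(s)$ in the same way, but with the integral starting at $K^{1/10}$. Let $\mathcal B_K$ be the event that $S_t\ge-A-t^{1/20}$ for $t\le K$.

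\begin{prop}\label{fac}
The functions $c_{A,K}$ are bounded uniformly for large $K$, and $\sup_s|c_{A,K}(s)-c'_{A,K}(s)|\to0$ as $K\to\infty$. Moreover
\begin{equation}\label{factor}
\nu_x\big[e^{-W(\phi)}G\big]=c_{A,K}(\phi(x))\;\Q_{0,K}\big[(S_K)_+\one_{\mathcal B_K}e^{-W(\phi\one_{B_L^c})}G\big]+o_K(1).
\end{equation}
\end{prop}

\begin{proof}
Apply \eqref{d1} to the right side of \eqref{split}, with $s=K$ and $r=n-K$. The error is $O(K^2e^{-cK})$, and the main term is
\[
\Q\Big[\one_{\mathcal B_K}e^{-\check W}\check G\int n^{3/2}p_{K,n-K}(S_K,y)\,\Xi_{\phi(x)}(y)\,dy\Big].
\]
For fixed $K$, Proposition \ref{walk}(a) gives uniform integrability as $N\to\infty$. Put $\Gamma=\Q_{0,K}[(S_K)_+\one_{\mathcal B_K}e^{-\check W}\check G]$. Propositions \ref{loc}(b) and \ref{walk}(b) bound the main term below by $c_{A,K}(\phi(x))\Gamma-o(1)$.

For an upper bound, first insert into \eqref{split} the conditions $S_K\ge K^{1/10}$ and $S_{n-K}\ge K^{1/10}$. By Proposition \ref{rep} this costs $o_K(1)$. The same argument now gives the upper bound $(1+\epsilon_K)c'_{A,K}(\phi(x))\Gamma+o_K(1)$.

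Both bounds apply also to $\phi=0$ and $G=1$. In that case $\Gamma$ converges to $\E D_K^A(\Sp)$, defined in the next subsection, which is bounded above and below by Proposition \ref{chaos}(b). It follows that $c_{A,K}(0)$ is bounded and that $c_{A,K}(0)-c'_{A,K}(0)\to0$. The difference $c_{A,K}(s)-c'_{A,K}(s)$ is nonnegative and decreases in $s$, so it tends to zero uniformly.

Finally, $\|S_K\|_{L^2(\Q_{0,K})}\le CK$. So the localisation in $\Gamma$ can be undone at a cost $O(Ke^{-cK})$.
\end{proof}

\begin{prop}\label{pos}
$W(\Sp)$ does not tend to zero in probability along any subsequence.
\end{prop}

\begin{proof}
We first show that $\liminf\nu_x(1)>0$ for some $A$. Apply \eqref{d1} to $n^{3/2}\one_{\mathcal B}\one\{0\le S_n\le1\}$, with $s=0$, $r=n-K$ and $A=K^2$. The error is $O(K^4e^{-cK})$, with a constant independent of $A$. For large $K$, the last $K$ increments have absolute values summing to at most $A/5$, with probability at least $1/2$. On this event Proposition \ref{walk}(b) bounds the Gaussian integral below by $cA^2$. So a large $K$ gives the claim.

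Keep this $A$, and take $\phi=1$. For each fixed $K$, the variable $\hat W$ is tight under $\Q$ by Proposition \ref{loc}(b). So is $\check W$, because it is tight under $\PP$ and the density of $\Q_{0,K}$ is bounded in $L^2(\PP)$. By \eqref{d2}, both are tight under $\nu_x$. Proposition \ref{rep}, the localisation estimates and the bound $S_n\ge-A-C$ then show that $W(\Sp)$ is tight under $\nu_x$. By \eqref{palm}, $\liminf\E[W^A(\Sp)e^{-W(\Sp)}]>0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Let $D_K^A$ be the restriction of \eqref{DK} to the points $y$ with $\sqrt2t-\Phi_t(y)\ge-A-t^{1/20}$ for all $t\le K$. Let $\mathcal E_A$ be the event that this inequality holds for all $y$ and all $t$. Letting $N\to\infty$ in Proposition \ref{up} shows that $\mathcal E_A$ has probability at least $1-C_1e^{-A}$. The following is proved in Appendix B.

\begin{prop}\label{chaos}
{\rm(a)} $D_K$ converges weakly, in probability, to a finite measure $\cZ$. Almost surely $\cZ$ has no atoms and charges every cap.

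{\rm(b)} For each $A$, the masses $D_K^A(\Sp)$ are uniformly integrable, and their expectations are bounded below by a positive constant.
\end{prop}

The functions $c_{A,K}$ are bounded, convex and decreasing in $s$, and they increase with $A$. Choose a sequence of values of $K$ along which $c_{A,K}\to c_A$ locally uniformly on $(0,\infty)$, for every $A$. Put $c_\infty=\sup_Ac_A$.

Substitute $y\mapsto y+r$ in $c'_{A,K}$, and note that $y+r\le(1+o(1))y$ on the range of integration. This gives $c_A(s)\le e^{-(\lambda-\sqrt2)r}c_{A'}(se^{-\lambda r})$ whenever $A'\ge A+|r|$. As $r$ may have either sign,
\begin{equation}\label{scale}
c_\infty(s)=c_\infty(1)\,s^{\sqrt2/\lambda-1},\qquad c_\infty(1)\in[0,\infty].
\end{equation}
No subsequence of $N$ has entered the definition of $c_\infty$.

Now take any subsequence along which $(W,X)$, together with the fields $X_t$, converges in law. Call the limit $(W_\infty,\Phi)$. The function $y_+e^{-\gamma y}$ is bounded, so we may pass to the limit in \eqref{palm} and \eqref{factor}. Along the subsequence,
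\[
\E[W^A(\phi)e^{-W(\phi)}G]=C_0\,\E\Big[G\int\phi(x)\,c_{A,K}(\phi(x))\,e^{-W_\infty(\phi\one_{B_L(x)^c})}D_K^A(dx)\Big]+o_K(1),
\]
where the caps on the right have their limiting size.

The indicator $\one_{B_L(x)^c}$ may be dropped. The error inside the expectation is at most a constant times
\[
\min\Big\{D_K^A(\Sp),\ W_\infty(\Sp)\sup_yD_K(B_L(y))\Big\},
\]
and this tends to zero in $L^1$ by Proposition \ref{chaos}.

On the left, replacing $W^A$ by $W$ costs at most $C_1e^{-A}$, since $we^{-w}\le1$. On the right, $\one_{\mathcal E_A}D_K\le D_K^A\le D_K$, and $D_K^A(\Sp)$ is uniformly integrable. Let $K\to\infty$, and write $F=e^{-W_\infty(\phi)}G$. We obtain
\[
C_0\,\E\big[\one_{\mathcal E_A}\cZ(\phi\,c_A(\phi))F\big]-C_1e^{-A}\le\E[W_\infty(\phi)F]\le C_0\,\E\big[\cZ(\phi\,c_A(\phi))F\big]+C_1e^{-A}.
\]
Let $A\to\infty$. Monotone convergence and \eqref{scale} give
\begin{equation}\label{id}
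\E\big[W_\infty(\phi)e^{-W_\infty(\phi)}G\big]=C_0c_\infty(1)\,\E\big[\cZ(\phi^{\sqrt2/\lambda})e^{-W_\infty(\phi)}G\big].
\end{equation}
For $G=1$ the left side is at most one, and is positive by Proposition \ref{pos}. Hence $0<c_\infty(1)<\infty$.

The admissible functions $G$ determine finite measures on $\sigma(\Phi)$. So \eqref{id}, applied to $s\phi$, says that $M(s)=\E[e^{-sW_\infty(\phi)}\mid\Phi]$ satisfies almost surely
\[
-sM'(s)=C_0c_\infty(1)\,s^{\sqrt2/\lambda}\,\cZ(\phi^{\sqrt2/\lambda})\,M(s),\qquad M(0+)=1.
\]
Solving this equation gives \eqref{stable} with $C_\lambda=\lambda C_0c_\infty(1)/\sqrt2$. The formula extends to $\phi\ge0$ by monotone convergence. It determines the joint law of $(W_\infty,\Phi)$, independently of the subsequence. \qed

\subsection{Proof of Theorem \ref{T1}}

Write $W_\lambda$ for $W(\Sp)$ at the parameter $\lambda$, and $M_N=\max X-m_N$. In the stereographic coordinate centred at a maximiser, $e^{\lambda X}=|P(z)|^{2\lambda}(1-u)^{\lambda N}$ for a polynomial $P$. Subharmonicity of $|P|^{2\lambda}$ gives $\int e^{\lambda X}d\sigma\ge e^{\lambda\max X}/(\lambda N+1)$. Hence, for $\lambda>2$,
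\[
\frac{e^{\lambda M_N}}{\lambda+1}\le W_\lambda\le e^{(\lambda-2)M_N}W_2 .
\]
By Theorem \ref{T2} and $\cZ(\Sp)>0$, each sequence $\log W_\lambda$ is tight. So $M_N$ is tight, and $M_N-\lambda^{-1}\log W_\lambda\to0$ in probability as $\lambda\to\infty$, uniformly in $N$.

Let $M_\infty$ be a subsequential limit of $M_N$. At each continuity point $r$ of its law,
\[
\mathrm{Prob}(M_\infty\le r)=\lim_{\lambda\to\infty}\lim_{N\to\infty}\E\exp(-e^{-\lambda r}W_\lambda)=\lim_{\lambda\to\infty}\E\exp\big(-C_\lambda e^{-\sqrt2r}\cZ(\Sp)\big).
\]
The last expectation is strictly decreasing in $C_\lambda$, so $C_\lambda$ converges in $[0,\infty]$. Since $M_\infty$ is finite, the limit $C_*$ is neither $0$ nor $\infty$. The limit law is continuous and does not depend on the subsequence. \qed

\section{Macroscopic external charges}\label{S5}

We prove Corollary \ref{C1}. First take the gas without external charges, and any cap $\Omega$. Then $\max_\Omega X-m_N$ is tight. The upper bound is Theorem \ref{T1}. For the lower bound, use
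\[
\int_\Omega Ne^{3(X-m_N)}d\sigma\le e^{\max_\Omega X-m_N}W_2
\]
together with \eqref{stable} and $\cZ(\Omega)>0$.

Now let $M=N(1+\sum_iQ_i)$, and let $V$ be the space of holomorphic sections of $\mathcal O(M-1)$ with its rotation invariant inner product. The projection $\Pi_V$ defines the gas \eqref{gas} with $M$ particles. The gas with external charges is defined by the projection $\Pi_E$ onto the subspace $E$ of sections vanishing at each $a_i$ to order at least $Q_iN$. Choose a closed cap $\Omega'$ in the interior of the droplet, with $\Omega$ in its interior.

Let $\mu$ be the equilibrium measure. By the Frostman conditions \cite{ST97}, for a suitable constant the function
\[
U=N\int\log d(\cdot,y)^2\mu(dy)+\sum_iQ_iN\log d(\cdot,a_i)^2+\text{const}
\]
is nonpositive, and vanishes on the droplet.

Let $e_x\in V$ be the normalised reproducing kernel at $x\in\Omega'$. Let $\chi$ be a smooth function supported in the droplet and equal to one near $\Omega'$. Write $\mathcal O(M-1)$ as the canonical bundle twisted by $\mathcal O(M+1)$. With the extra weight $e^{-U}$, the twist has curvature at least that of $\mathcal O(1)$. H\"ormander's estimate \cite{De12} therefore gives a solution of $\bar\partial v=e_x\bar\partial\chi$ with
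\[
\int|v|^2e^{-U}\le C\int|e_x|^2|\bar\partial\chi|^2\le Ce^{-cN}.
\]
The poles of $e^{-U}$ force $\chi e_x-v\in E$. So $e_x$ is exponentially close to $E$, and $(\Pi_V-\Pi_E)(x,x)\le Ce^{-cN}$ on $\Omega'$.

Since $\Pi_E\le\Pi_V$, the two gases can be coupled so that the first is a subset of the second \cite{Ly14}. They then coincide on $\Omega'$ with probability $1-O(e^{-cN})$.

In either gas, a Lipschitz linear statistic has variance at most $C$ times the square of its Lipschitz constant. By the double integral formula for the variance, it suffices to check this for a Cartesian coordinate $q$. For the gas defined by $E$, that variance is at most
\[
\|(1-\Pi_V)q\Pi_V\|_{\rm HS}^2+\|(\Pi_V-\Pi_E)q\Pi_E\|_{\rm HS}^2 .
\]
The first term is bounded by Proposition \ref{lin}. The operator $\Pi_Vq\Pi_V$ is a multiple of a generator of rotations, so it lowers orders of vanishing by at most one. The operator in the second term thus has rank at most $k+1$ and norm at most one.

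Finally, for $y\in\Omega$, split $\log d(y,\cdot)^2$ by a smooth cutoff that is supported in $\Omega'$ and equals one near $\Omega$. With probability tending to one the near parts agree for the two gases, and their means differ by $o(1)$ uniformly. The far parts are smooth in both variables. After centring they are bounded in $L^2(H^2(\Omega))$, by the variance bound, and so are tight in the supremum norm. As $m_M-m_N=O(1)$, the corollary follows. \qed

\appendix
\section*{Appendix A}

We prove Proposition \ref{walk}. Let $q_\ell(y,y')$ be the $\ell$-step density of the standard Gaussian walk, killed if it is negative at an intermediate time. The classical ballot estimates \cite{AS10,CC13} state that
\[
q_\ell(y,y')\le C\ell^{-3/2}(1+y_+)(1+y'_+),\qquad\ell^{3/2}q_\ell(y,y')\to\sqrt{2/\pi}\,V(y)V(y').
\]
The convergence is locally uniform for $y,y'>0$, and $V(y)/y\to1$ as $y\to\infty$. Steps of variance $h$ are covered by scaling.

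(a) Between $s$ and $r$ the barrier is at least $-\Lambda-\tau^{1/20}$, where $\tau=\min\{t-s,r-t\}$. Paths staying above $-\Lambda$ satisfy the claimed bound. Any other path has its intermediate minimum at some time $t$, in an interval $[-\Lambda-j-1,-\Lambda-j)$ with $0\le j\le\tau^{1/20}$. Such paths contribute at most
\[
C(\Lambda+|y|+j)(\Lambda+|y'|+j)(t-s)^{-3/2}(r-t)^{-3/2}.
\]
Sum over $j$ and $t$, using $\sum_\tau\tau^{3/20-3/2}<\infty$.

(b) For the lower bound, require the interpolating Brownian motion to stay above $-A$, and use the reflection principle. For the upper bound, paths staying above $-K^{1/12}$ contribute in the limit
\[
\sqrt{2/\pi}\,V(y+K^{1/12})V(y'+K^{1/12})=(1+o(1))\sqrt{2/\pi}\,yy'.
\]
Any other path has its minimum at a time with $A+\rho(t)^{1/20}\ge K^{1/12}$. For large $K$ this forces $\rho(t)\ge2K$. As in (a), these paths contribute at most $Cyy'\sum_{\rho\ge2K}\rho^{3/20-3/2}$. \qed

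\section*{Appendix B}

We prove Proposition \ref{chaos}. This is the usual construction of critical chaos \cite{DRSV14,Po18}. Our averages are not Euclidean convolutions, so we give a proof, following the truncated second moment method of \cite{Be17,Po18}.

Put $\mathsf S_t(y)=\sqrt2t-\Phi_t(y)$. The exponential in \eqref{DK} is $e^{K-\sqrt2\mathsf S_K(y)}$. Tilting by it makes $\mathsf S(y)$ a standard Gaussian walk, whose expectation we denote by $\mathsf E$. The process $\mathsf S_K\one\{\mathsf S_t\ge0,\ t\le K\}$ is a submartingale, so $\E D_K^A(\Sp)\ge\mathsf E(\mathsf S_1)_+>0$.

Apply Proposition \ref{walk}(a) to $p_{t,b}(y,0)$ and let $b\to\infty$. Bounding the part of the walk after time $K$ from below by reflection gives
\begin{equation}\tag{B.1}\label{surv}
\mathsf E\big[(\mathsf S_K)_+;\ \mathsf S_r\ge-A-r^{1/20},\ t<r\le K\ \big|\ \mathsf S_t=y\big]\le C\Lambda(\Lambda+|y|),\qquad\Lambda=A+t^{1/20}.
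\end{equation}

\emph{Truncation.} Call $y$ good up to time $K$ if $t^{1/10}-R\le\mathsf S_t(y)\le t+R$ for all $t\le K$. Let $\tilde D_K^R$ be the restriction of $D_K$ to these points. Consider the expected $D_K^A$-mass of the points that fail at time $t$. For failure below, it is $O(t^{-11/10})$ by Proposition \ref{walk}(a) and \eqref{surv}, and it is zero unless $t\to\infty$ with $R$. For failure above, it is $O(e^{-c(t+R)})$. Hence
\begin{equation}\tag{B.2}\label{trunc}
\text{the $D_K^A$-mass of the points that are not good tends to $0$ in $L^1$ as $R\to\infty$,}
\end{equation}
uniformly in $K$.

\emph{Nearby pairs.} Let $K\le K'$, and let $t$ be the first time at which the caps $\{d^2\le v_t\}$ about $x$ and $y$ are disjoint. The increments at $x$ and at $y$ after time $t$ are independent, because their test functions have disjoint supports. Those at $x$ are independent of $\Phi_t(x)$. Those at $y$ have covariance $O(e^{-t})$ with it, also after summation, so tilting by $\Phi_t(x)$ shifts their partial sums by a bounded amount.

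On the good event, $e^{t-\sqrt2\mathsf S_t(y)}\le C_Re^{t-\sqrt2t^{1/10}}$, and both walks are at most $t+R$ at time $t$. Start both from this maximal height and use \eqref{surv}. For $t\le K$, the density of $\E[\tilde D_K^R\otimes\tilde D_{K'}^R]$ at $(x,y)$ is then at most
\[
C_R\,t^Ce^{t-\sqrt2t^{1/10}}.
\]
For $t>K$ the same bound holds with $K$ in place of $t$, by bounding the density of $\tilde D_K^R$ pointwise. Pairs with separation time at least $t$ have measure $O(e^{-t})$. So the second moments are bounded, and a shrinking neighbourhood of the diagonal contributes uniformly little. With \eqref{trunc}, this proves (b).

\emph{Fixed pairs.} Let $x,y$ be neither equal nor antipodal. The covariance operator of the two sequences of increments is the identity plus an operator of finite rank with exponentially decaying entries. It is invertible, since a function that is radial about both points is constant.

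Under the double tilt, the two paths up to times $K,K'$ therefore have a Gaussian density with respect to two independent walks. On good paths, whose $r$-th increments are $O(r+R)$, this density converges uniformly, as $K,K'\to\infty$, to a function continuous in the product topology. For a single walk, $(\mathsf S_K)_+\one\{\text{good up to }K\}$ is a supermartingale up to summable errors $O(e^{-cK^{1/5}})$. So the measures that it defines on the compact space of good paths converge weakly. Hence the density of $\E[\tilde D_K^R\otimes\tilde D_{K'}^R]$ at $(x,y)$ converges.

\emph{Conclusion.} By dominated convergence, $\tilde D_K^R(\phi)$ is Cauchy in $L^2$ for each continuous $\phi$. The limit measure has no atoms, by the estimate near the diagonal, and it increases with $R$. On $\mathcal E_A$ we have $D_K=D_K^A$. So \eqref{trunc} shows that $D_K$ converges in probability to the increasing limit $\cZ$, which is finite and has no atoms.

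By (b) and rotation invariance, any given cap has positive mass with positive probability. Adding a smooth function to $\Phi$ changes the density of $D_K$ by bounded factors, except where $|\mathsf S_K|$ is bounded. That set contributes $O(K^{-1/2})$ in expectation. Positivity on a cap is therefore a tail event for the independent coefficients of $\Phi$ in spherical harmonics, and has probability one. \qed

\end{document}
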